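\documentclass[11pt]{amsart}
\usepackage[text={450pt,575pt},headheight=9pt,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,tikz}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\sv}{\sigma^\vee}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
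\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\PL}{\operatorname{PL}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\cone}{\operatorname{cone}}

\begin{document}
\title{Versal deformations of toric pairs in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the miniversal deformation of an affine toric variety together with its toric boundary. There is no restriction on the dimension, on the singularities, or on the degrees that are involved. The base consists of piecewise linear solutions of a Monge--Amp\`ere equation on the dual cone, and the family is an algebra of theta functions. For a Gorenstein toric singularity the relevant solutions are exactly the convex ones, and the family is versal for the singularity itself. This extends Altmann's Minkowski scheme from one degree to all degrees.
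\end{abstract}

\maketitle

\section{Introduction}

Toric varieties enter classification problems as degenerate fibres. Their smoothings are used in the moduli theory of surfaces \cite{KSB} and in the search for Fano manifolds \cite{CFP}. One would therefore like to know all deformations of an affine toric variety $X$. From the point of view of mirror symmetry, one would like to know those of the pair $(X,\partial X)$, where $\partial X$ is the toric boundary. The torus splits the first order deformations into homogeneous pieces, and each piece is described by Minkowski summands of a polyhedron \cite{Alt00}. The difficulty is the interaction between different degrees.

For surfaces the versal deformation is well understood \cite{KSB,Chr,Ste}. For isolated Gorenstein singularities of higher dimension only one degree occurs, and the versal deformation is due to Altmann \cite{Alt97}. His construction was carried over to other primitive degrees by Altmann and Kastner \cite{AK} and by Altmann, Constantinescu and Filip \cite{ACF}, under assumptions on the edges of the polyhedron. Filip treated all multiples of one primitive degree, first for Gorenstein pairs and special degrees \cite{Fil20}, and recently for every $X$ and every degree \cite{Fil26}. Some families that mix different degrees appear in \cite{Mav,Fil25}, but they are not versal in general. Ilten and Robins \cite{IR} handle all degrees for locally trivial deformations, which are trivial when $X$ is affine. In this paper we treat all degrees at once, for an arbitrary toric pair.\\

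Let $k$ be a field of characteristic $0$, let $N$ and $M$ be dual lattices of rank $d\geq 2$, and let $\sigma\subset N_\RR$ be a pointed rational polyhedral cone of dimension $d$. We write $S=\sv\cap M$, and $S^\circ$ for the set of lattice points in the interior of $\sv$. Then
\[
X=\Spec k[S],\qquad \partial X=\Spec k[S]/k[S^\circ].
\]

The idea of the construction is as follows. Consider a deformation of the pair over a local Artin ring $(A,\mm)$. Its open torus is $\Spec A[M]$, and it carries a volume form with a logarithmic pole along the boundary. We lift each monomial $\chi^p$, $p\in S$, to a function
\[
z_p=\chi^p\exp\varphi(p),\qquad \varphi(p)\in\mm[M],
\]
which is a unit wherever $\chi^p$ is. For a non-trivial deformation $\varphi$ cannot be linear, but it can be piecewise linear. Each domain of linearity then provides coordinates on the torus, and we ask that the volume form be the standard one in all of them. In coordinates $p_i$ on $M$ and $\chi_i$ on the torus, this is the Monge--Amp\`ere equation
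\begin{equation}\label{eq MA}
\det\Big(\delta_{ij}+\chi_i\frac{\partial^2\varphi}{\partial\chi_i\,\partial p_j}\Big)=1 .
\end{equation}
Write $\varphi=\sum_m\varphi_m\chi^m$. The linear part of \eqref{eq MA} is the derivative of $\varphi_m$ in the direction $m$, so the equation can be solved by integrating along straight lines. Definition~\ref{def norm} gives a normalization that removes the trivial deformations. Our main result is the following.

\begin{theorem}\label{th intro}
Let $X$ be an affine toric variety as above.
\begin{enumerate}
\item The normalized piecewise linear solutions of \eqref{eq MA} on $\sv$ are freely parametrized by their boundary values. They form a formal affine space $\widehat\cP$.
\item Each solution determines theta functions $\vartheta_p\in A[M]$ that lift the monomials. Let $\cM\subseteq\widehat\cP$ be the closed subscheme on which $\vartheta_p$ has no pole along the boundary, for the finitely many $p$ in the Hilbert basis of $S$. Over $\cM$,
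\[
B=\bigoplus_{p\in S}A\vartheta_p\quad\text{is a ring, and}\quad I=\bigoplus_{p\in S^\circ}A\vartheta_p\quad\text{is an ideal of }B.
\]
\item The family $(\Spec B,\Spec B/I)$ over $\cM$ is a miniversal deformation of $(X,\partial X)$.
\end{enumerate}
\end{theorem}

The equations of $\cM$ can be checked on the faces of $\sigma$ of dimension at most two. In the Gorenstein case they have a closed form. There $\sigma$ is the cone over a lattice polytope $P=\sigma\cap[R=1]$, and $\partial X$ is cut out by $u=\chi^R$. The bend of a solution along a wall $\dd$ is recorded by a wall function $f_\dd\in 1+\mm[M]$.

\begin{theorem}\label{th intro gor}
Let $X$ be Gorenstein. Then $\cM$ consists of the normalized solutions that descend to $M_\RR/\RR R$ and are convex in the following sense. Subdivide so that the walls refine the normal fan of $P$. If a wall $\dd$ is dual to a vertex or to an edge of $P$ of lattice length $\ell\geq 0$, then $u^\ell f_\dd$ is regular on the toric chart of that vertex or edge. Moreover, the family over $\cM$ is versal for $X$ itself.
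\end{theorem}

In the degrees $\ZZ R$ this gives back the equations of \cite{Alt97,Fil20}. It also yields all $\QQ$-Gorenstein deformations of $\QQ$-Gorenstein toric singularities and of toric Fano varieties (Corollary~\ref{cor qg}). Theorem~\ref{th intro} implies that every deformation of a polarized toric pair has a canonical basis of sections (Corollary~\ref{cor proj}). Mixing degrees produces components of a new kind: for the cone over a quartic scroll, two degrees already give a base that is a three-dimensional node (Proposition~\ref{prop node}).

The result has two limits. If $X$ is not Gorenstein, then $\partial X$ need not extend to every deformation of $X$, and we describe only deformations of the pair. Also, we give the base as a scheme, but we do not classify its irreducible components.\\

A solution of \eqref{eq MA} is a consistent scattering diagram in the sense of Kontsevich and Soibelman \cite{KS} and of Gross and Siebert \cite{GS}, and our normalization is modelled on that of \cite{GS}. Theta functions, and the idea of reading off the coefficient of $\chi^q$ in a chamber next to $q$, come from \cite{GHS,GHKK}. Their use for producing particular deformations of toric threefolds was proposed in \cite{CFP}; see also \cite{BCL}. Chan, Leung and Ma \cite{CLM} extract scattering diagrams from Maurer--Cartan elements that govern logarithmic smoothings. What we add is that every deformation of every toric pair arises from such a diagram, over any Artin base, and that this gives a miniversal family. Our proofs do not rely on these papers, and they involve no computation of $T^2$.

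Section~\ref{sec prel} fixes the notation. We solve \eqref{eq MA} in Section~\ref{sec MA}, construct the family in Section~\ref{sec theta}, and prove versality in Section~\ref{sec vers}. Section~\ref{sec gor} treats the Gorenstein case, and Section~\ref{sec node} the quartic scroll.

\section{Preliminaries}\label{sec prel}

\subsection{The setup}
The letters $v,w$ always denote primitive generators of rays of $\sigma$, and $F_v:=\sv\cap v^\perp$ is the facet dual to $v$. For a face $\tau\leq\sigma$ we put $S_\tau:=\tau^\vee\cap M$. In particular $S_v=\{q\in M:\pr vq\geq0\}$, and we put $S_v^\circ:=\{q\in M:\pr vq>0\}$. We abbreviate $A[\tau^\perp\cap M]$ to $A[\tau^\perp]$. The standard volume form of the torus is $\Omega=d\log\chi_1\wedge\dots\wedge d\log\chi_d$.

Throughout, $(A,\mm)$ is a local Artin $k$-algebra with residue field $k$. A \emph{small extension} is a surjection $A\to\bar A$ whose kernel $J$ satisfies $\mm J=0$. A bar denotes reduction modulo $J$. Since $\mm$ is nilpotent, Nakayama's lemma holds for arbitrary $A$-modules.

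A \emph{deformation of the pair} over $A$ is a flat $A$-algebra $B$ with an ideal $I$ such that $B/I$ is flat, together with an identification of $(B\otimes k,I\otimes k)$ with $(k[S],k[S^\circ])$. The isomorphism classes form the functor $\Def_{(X,\partial X)}$.

Its tangent space is usually infinite-dimensional, so we use the following language. The \emph{formal affine space} of a vector space $V$ is the functor $\widehat V(A)=V\otimes\mm$. A \emph{power series} on it is a natural map $\widehat V(A)\to\mm$, and a \emph{closed subscheme} is the common zero set of a collection of power series. A family over a closed subscheme $\cM$ is \emph{versal} if the map from $\cM$ to the deformation functor is smooth. It is \emph{miniversal} if this map is also bijective on tangent spaces. For finite-dimensional tangent spaces this is a hull in the sense of \cite{Sch}.

\subsection{Deformations inside the torus}\label{subsec torus}
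The ring $k[S]$ is Cohen--Macaulay with canonical module $\omega_X=k[S^\circ]\,\Omega$, and $\Ext^1(\omega_X,\omega_X)=0$; see \cite[Theorems 6.3.5 and 3.3.10]{BH}. Hence a flat deformation $B$ of $k[S]$ has a relative dualizing module $\omega$. It is flat over $A$, it commutes with base change, and it equals $\Omega^d_{B/A}$ on the smooth locus \cite[Sections 3.5 and 3.6]{Con}.

For a $B$-module $E$ and a face $\tau\le\sigma$, let $E_\tau$ be the module of sections over the open set $\Spec k[S_\tau]$. Lifting $\chi_1,\dots,\chi_d$ to $B_0$ gives an isomorphism $B_0\cong A[M]$, which we call a \emph{trivialization}.

\begin{lemma}\label{lem hartogs}
For $E=B$ and $E=\omega$ the map $E_\tau\to E_0$ is injective, and $E_\tau=\bigcap_{v\in\tau}E_v$.
\end{lemma}
\begin{proof}
This is clear for $A=k$. By flatness it holds for the graded modules of the $\mm$-adic filtrations. So the maps $E_\tau\to E_0$ are injective and strictly compatible with the filtrations, and an element of the intersection has the same leading term as some element of $E_\tau$. Subtract that element and repeat.
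\end{proof}

\subsection{Piecewise linear functions}
Let $V$ be a $k$-vector space. We denote by $\PL(V)$ the space of maps $\eta:\sv\cap M_\QQ\to V$ that are $\QQ$-linear on the cones of some finite rational fan with support $\sv$. The maximal cones are called \emph{chambers}, and a common facet of two chambers is a \emph{wall}. A \emph{boundary chamber} is a pair $(C,v)$ such that the chamber $C$ has a facet in $F_v$. We refine the fan whenever this is convenient; no definition below is affected.

For a chamber $C$ let $\eta_C:M_\QQ\to V$ be the linear extension of $\eta|_C$. For $m\in M$, the derivative $\partial_m\eta$ is the piecewise constant function $C\mapsto\eta_C(m)$. It vanishes if and only if $\eta$ is constant along the lines parallel to $m$.

If $m\notin S$, then the half line from a point $p\in\sv$ in the direction $m$ leaves $\sv$ at a point $\rho_m(p)$ of
\[
E_m:=\bigcup_{\pr vm<0}F_v .
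\]
The retraction $\rho_m:\sv\to E_m$ is piecewise linear. So every piecewise linear function on $E_m$ extends uniquely to an $\eta$ with $\partial_m\eta=0$.

\begin{lemma}\label{lem int}
Let $m\ne0$. Let $s$ be a $V$-valued function on the chambers that does not jump across the walls whose linear span contains $m$. Then $s=\partial_m\eta$ for some $\eta\in\PL(V)$. If $m\notin S$, we can achieve $\eta|_{E_m}=0$.
\end{lemma}
\begin{proof}
Replacing $m$ by $-m$ if necessary, we may assume that $m\notin S$. Using a $\QQ$-basis of $V$, we may assume that $s$ has rational values. Put
\[
\eta(p):=-\int_{t\geq0,\ p+tm\in\sv}s(p+tm)\,dt .
\]
Let $\pi$ be the projection along $m$. Choose a rational fan on $\pi(\sv)$ such that the image of each cone of the given fan is a union of its cones. Over the interior of a maximal cone $K$, the chambers are separated by graphs of linear functions. So $\eta$ is continuous and piecewise linear there, and it extends to $\pi^{-1}(K)\cap\sv$.

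Consider the line over a general point of a common facet of two maximal cones $K,K'$. Apart from finitely many points, its intersection with $\sv$ lies in the interiors of chambers and of walls parallel to $m$. Near such points $s$ is constant by assumption. Hence the two extensions agree on this line, and therefore over $K\cap K'$. Since $\pi(\sv)$ is convex, all the extensions glue. The result has the required properties.
\end{proof}

\section{The Monge--Amp\`ere equation}\label{sec MA}

\subsection{Wall functions}
Let $g$ be an automorphism of $A[M]$ that is the identity modulo $\mm$. We define $\Jac(g)$ by $g\Omega=\Jac(g)\,\Omega$, so that $\Jac(gh)=\Jac(g)\cdot g(\Jac h)$. Writing $\ct$ for the constant term, we have
\begin{equation}\label{eq res}
\ct\big(g(f)\Jac(g)\big)=\ct(f)\qquad\text{for all }f\in A[M].
\end{equation}
Indeed, exact forms have no constant term, $\chi^m\Omega$ is exact for $m\neq0$, and $g\Omega-\Omega$ is exact.

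Let $\varphi=\sum_m\varphi_m\chi^m\in\PL(\mm[M])$; this is a finite sum. Each chamber $C$ gives an automorphism
\[
g_C:A[M]\to A[M],\qquad \chi^p\mapsto\chi^p\exp\varphi_C(p),
\]
and $\Jac(g_C)$ is the determinant in \eqref{eq MA}.

\begin{definition}
We call $\varphi$ a \emph{solution} if $\Jac(g_C)=1$ for all chambers $C$.
\end{definition}

If $J$ is the kernel of a small extension and $\eta_m\in\PL(J)$, then
\begin{equation}\label{eq lin}
\text{adding }\textstyle\sum_m\eta_m\chi^m\text{ to }\varphi\text{ adds }\sum_m(\partial_m\eta_m)\,\chi^m\text{ to the Jacobians.}
\end{equation}

Let $\dd=C\cap C'$ be a wall, and let $n\in N$ be its primitive normal that is positive on $C'$. For any $\varphi$, the automorphism $h=g_C^{-1}g_{C'}$ fixes $A[n^\perp]$. Hence there is a \emph{wall function} $f_\dd\in1+\mm[M]$ with
\begin{equation}\label{eq wall}
h(\chi^p)=\chi^pf_\dd^{\pr np},\qquad \varphi_{C'}(p)-\varphi_C(p)=\pr np\, g_C(\log f_\dd).
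\end{equation}

\begin{lemma}\label{lem wall}
\begin{enumerate}
\item If $\varphi$ is a solution, then $f_\dd\in A[n^\perp]$.
\item If $\varphi$ is a solution modulo the kernel $J$ of a small extension, then $\Jac(g_{C'})-\Jac(g_C)$ contains no monomial $\chi^m$ with $m\in n^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Jac(h)=1+\theta_n\log f_\dd$, where $\theta_n\chi^m=\pr nm\chi^m$. In (1) we get $\theta_n\log f_\dd=0$. In (2) the chain rule gives $\theta_n\log f_\dd\in J[M]$ and $\Jac(g_{C'})-\Jac(g_C)=\theta_n\log f_\dd$.
\end{proof}

\subsection{Normalized solutions}
Let $\varphi$ be a solution. For a chamber $C$ and $q\in M$, let $\lambda_{C,q}(f)$ be the coefficient of $\chi^q$ in $g_C^{-1}f$. By \eqref{eq res}, it equals $\ct(f\cdot g_C\chi^{-q})$. So for $q\in S$ all the chambers containing $q$ give the same functional
\begin{equation}\label{eq lambda}
\lambda_q(f):=\ct\big(f\,\chi^{-q}e^{-\varphi(q)}\big).
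\end{equation}

We fix a point of $\sv$ that lies on no rational hyperplane, and we denote by $C_0$ the chamber containing it.

\begin{definition}\label{def norm}
A solution is \emph{normalized} if
\begin{itemize}
\item[(N1)] $\varphi_{C_0}=0$, and
\item[(N2)] for every wall $\dd$, no monomial $\chi^m$ with $m\in\dd$ occurs in $\log f_\dd$.
\end{itemize}
\end{definition}

The chambers containing a point $m$ are connected through the walls containing $m$. So by \eqref{eq wall}, condition (N2) is equivalent to the following:
\begin{equation}\label{eq N2}
\text{for each }m\in S\text{, the linear form }\lambda_m\circ\varphi_C\text{ is the same for all chambers }C\ni m.
\end{equation}

\begin{lemma}\label{lem lift}
Let $A\to\bar A$ be a small extension, and let $\varphi^0\in\PL(\mm[M])$ lift a normalized solution over $\bar A$.
\begin{enumerate}
\item There is a solution $\varphi=\varphi^0+\sum_m\eta_m\chi^m$ that satisfies \textup{(N2)}, where $\eta_m\in\PL(J)$, and $\eta_m|_{E_m}=0$ for all $m\notin S$.
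\item The function $\varphi-\varphi_{C_0}$ is a normalized solution. Its automorphisms are $g_{C_0}^{-1}g_C$, and $\varphi_{m,C_0}(m)=0$ for all $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Jacobians of $\varphi^0$ are $1+\sum_ms_m\chi^m$, where each $s_m$ is a $J$-valued function on the chambers. We have $s_0=0$ by \eqref{eq res}. For $m\ne0$, Lemma~\ref{lem wall}(2) shows that Lemma~\ref{lem int} applies to $-s_m$. By \eqref{eq lin}, the resulting functions $\eta_m$ give a solution $\varphi$.

Now let $m\in S$, and choose a chamber $C_1\ni m$. For $C\ni m$, the linear forms $\lambda_m\circ(\varphi_C-\varphi_{C_1})$ take values in $J$, because $\bar\varphi$ is normalized. They vanish at $m$ and agree on common faces. Hence they glue to a function on the fan of the cones $C+\RR m$, whose support contains $\sv$. This gives $\psi_m\in\PL(J)$ with $\partial_m\psi_m=0$, and only finitely many $\psi_m$ are non-zero. Then $\varphi-\sum_{m\in S}\psi_m\chi^m$ is a solution that satisfies \eqref{eq N2}. This proves (1).

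Since $\varphi_{C_0}$ takes values in $J[M]$, the equation $\Jac(g_{C_0})=1$ says that $\varphi_{m,C_0}(m)=0$ for all $m$. Now (2) follows from \eqref{eq lin} and \eqref{eq N2}.
\end{proof}

For $m\notin S$, let $\cP_m$ be the space of $k$-valued piecewise linear functions on $E_m$, modulo the linear forms that vanish at $m$. We put $\cP:=\bigoplus_{m\notin S}\cP_m$. The next result is Theorem~\ref{th intro}(1).

\begin{theorem}\label{th free}
The map $\varphi\mapsto(\varphi_m|_{E_m})_{m\notin S}$ is a bijection from the normalized solutions over $A$ to $\widehat\cP(A)$.
\end{theorem}
\begin{proof}
We use induction over small extensions. Given boundary values over $A$, let $\bar\varphi$ be the normalized solution that belongs to their reduction. Using the retractions $\rho_m$, we find a lift $\varphi^0$ of $\bar\varphi$ with the given boundary values. Lemma~\ref{lem lift} turns it into a normalized solution with the same image in $\widehat\cP(A)$.

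Two normalized solutions with the same image agree modulo $J$ by induction. So they differ by $\sum\eta_m\chi^m$, with $\eta_m\in\PL(J)$ and $\partial_m\eta_m=0$. If $m\notin S$, then $\eta_m$ agrees on $E_m$ with a linear form that vanishes at $m$. If $m\in S$, then by \eqref{eq N2} it agrees with such a form on all the chambers containing $m$, and $p+tm$ lies in one of these for $p\in\sv$ and $t\gg0$. In both cases $\eta_m$ is linear on $\sv$. By (N1) it is zero.
\end{proof}

\begin{remark}
Taking the logarithm of \eqref{eq MA} gives
\[
\partial_m\varphi_m=\sum_{j\geq2}\frac{(-1)^j}{j}\sum_{m_1+\dots+m_j=m}(\partial_{m_1}\varphi_{m_2})(\partial_{m_2}\varphi_{m_3})\cdots(\partial_{m_j}\varphi_{m_1}).
\]
This formula describes how different degrees interact. The right hand side has order at least two in $\varphi$. So the solution is computed from its boundary values by finitely many integrations of piecewise constant functions.
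\end{remark}

\section{Theta functions}\label{sec theta}

\subsection{The family}
For a solution $\varphi$ we define a subring of $A[M]$ and an ideal in it by
\[
B_\varphi:=\bigcap_{(C,v)}g_CA[S_v],\qquad I_\varphi:=\bigcap_{(C,v)}g_CA[S_v^\circ],
\]
where $(C,v)$ runs through the boundary chambers.

We extend \eqref{eq lambda} to all $q\in M$. For each $v$, fix a point of $F_v$ that lies on no rational hyperplane other than $v^\perp$. It determines a boundary chamber $(C_v,v)$. For each $q\notin S$, fix a $v$ with $\pr vq<0$, and put $\lambda_q:=\lambda_{C_v,q}$. There are only finitely many chambers, so $L(f):=\sum_{q}\lambda_q(f)\chi^q$ is a finite sum. The $A$-linear map $L$ is the identity modulo $\mm$, and hence it is invertible.

\begin{definition}\label{def reg}
The \emph{theta functions} of $\varphi$ are
\[
\vartheta_p:=L^{-1}\chi^p=\sum_{j\geq0}(1-L)^j\chi^p,\qquad p\in M .
\]
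They form the basis of $A[M]$ dual to the $\lambda_q$. We call $\varphi$ \emph{regular} if
\begin{equation}\label{eq base}
\lambda_{C,q}(\vartheta_p)=0
\end{equation}
for all $p$ in the Hilbert basis of $S$, all boundary chambers $(C,v)$, and all $q$ with $\pr vq<0$. We denote by $\cM(A)$ the set of regular normalized solutions over $A$.
\end{definition}

If we label the boundary chambers by general points of the facets, as above, then the left hand sides of \eqref{eq base} commute with base change. So they are power series on $\widehat\cP$, and $\cM$ is a closed subscheme. The next result gives Theorem~\ref{th intro}(2).

\begin{proposition}\label{prop family}
A solution $\varphi$ is regular if and only if the reduction $B_\varphi\to k[S]$ is surjective. In that case the following hold.
\begin{enumerate}
\item $B_\varphi=\bigoplus_{p\in S}A\vartheta_p$ and $I_\varphi=\bigoplus_{p\in S^\circ}A\vartheta_p$. So $(B,I)=(B_\varphi,I_\varphi)$ is a deformation of the pair, and it commutes with base change.
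\item $B_v=g_CA[S_v]$ and $I_v=g_CA[S_v^\circ]$ for every boundary chamber $(C,v)$.
\item $\omega=I\,\Omega$.
\end{enumerate}
\end{proposition}
\begin{proof}
The functionals $\lambda_q$ with $q\notin S$ vanish on $B_\varphi$. So $B_\varphi$ lies in $\Theta:=\bigoplus_{p\in S}A\vartheta_p$. If $\varphi$ is regular, then the ring $B_\varphi$ contains lifts of the generators of $k[S]$, and it surjects onto $k[S]=\Theta/\mm\Theta$. If it surjects, then $B_\varphi=\Theta$ by Nakayama's lemma, and $\varphi$ is regular.

Assume this. Then $B=B_\varphi$ is a flat deformation of $k[S]$. The ring $B_v$ arises from $B$ by inverting a lift of $\chi^p$, for $p$ in the relative interior of $F_v$. This lift is a unit in $g_CA[S_v]$. The resulting map $B_v\to g_CA[S_v]$ of flat $A$-algebras is bijective modulo $\mm$, and hence bijective. In the same way $B_0=A[M]$.

Since $g_C$ preserves $\Omega$, we have $\omega_v=g_C(A[S_v^\circ])\,\Omega$. Lemma~\ref{lem hartogs} now gives (3), and with it the rest of (2). By (3), the ideal $I$ surjects onto $k[S^\circ]$. Each $q\in S\setminus S^\circ$ lies in $C\cap F_v$ for some boundary chamber $(C,v)$, so $\lambda_q$ vanishes on $I$. Thus $I\subseteq\bigoplus_{p\in S^\circ}A\vartheta_p$, and equality holds by Nakayama's lemma.
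\end{proof}

In particular, neither regularity nor the functions $\vartheta_p$, $p\in S$, of a regular solution depend on the auxiliary choices. The multiplication in $B_\varphi$ is
\[
\vartheta_p\vartheta_{p'}=\sum_{q\in S}\ct\big(\vartheta_p\vartheta_{p'}\chi^{-q}e^{-\varphi(q)}\big)\,\vartheta_q .
\]

\subsection{The local equations}

\begin{proposition}\label{prop local}
A solution is regular if and only if the following two conditions hold.
\begin{itemize}
\item[(a)] For each $v$, the ring $B_v:=g_CA[S_v]$ does not depend on the boundary chamber $(C,v)$.
\item[(b)] For each two-dimensional face $\tau=\cone(v,w)$, the ring $B_v\cap B_w$ surjects onto $k[S_\tau]$.
\end{itemize}
\end{proposition}
\begin{proof}
The conditions are necessary by Proposition~\ref{prop family} and Lemma~\ref{lem hartogs}. Assume that they hold, and let $p\in S$. We show by induction on $j$ that $\chi^p$ has a lift $f$ that lies in $B_v+\mm^j[M]$ for all $v$. This is clear for $j=1$, and for large $j$ it proves regularity.

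Given such an $f$, let $c_{q,v}\in\mm^j/\mm^{j+1}$ be the class of $\lambda_{C_v,q}(f)$, for $\pr vq<0$. Let $\cone(v,w)$ be a face. Using (b) to remove leading terms one after the other, we write $f=f'+f''$ with $f'\in B_v\cap B_w$ and $f''\in\mm^j[M]$. If $q$ is negative on both $v$ and $w$, then $c_{q,v}$ and $c_{q,w}$ both equal the class of the coefficient of $\chi^q$ in $f''$.

The vertices of a polytope that lie in an open half space span a connected subgraph of its edge graph. Applying this to a cross-cut of $\sigma$, we see that $c_{q,v}$ does not depend on $v$. Lift it to $c_q\in\mm^j$, with $c_q=0$ when the class is zero. Then $f-\sum_{q\notin S}c_q\chi^q$ has the required property for $j+1$.
\end{proof}

\section{Versality}\label{sec vers}

\subsection{The proof of the main theorem}

\begin{proposition}\label{prop smooth}
Let $A\to\bar A$ be a small extension, let $(B,I)$ be a deformation over $A$, and let $\bar\varphi\in\cM(\bar A)$. Every isomorphism $(\bar B,\bar I)\cong(B_{\bar\varphi},I_{\bar\varphi})$ of deformations lifts to an isomorphism $(B,I)\cong(B_\varphi,I_\varphi)$, for some lift $\varphi\in\cM(A)$ of $\bar\varphi$.
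\end{proposition}
\begin{proof}
The given isomorphism induces a trivialization of $\bar B$. We lift it to $B$.

\emph{Step 1: the volume form.} By Proposition~\ref{prop family}(3), multiplication by $\Omega$ is an isomorphism $\bar I\to\bar\omega$. The obstruction to lifting it to a map $I\to\omega$ lies in $\Ext^1_B(I,\omega_X\otimes J)$. Since $I$ is flat over $A$, this group equals $\Ext^1_{k[S]}(\omega_X,\omega_X)\otimes J=0$. Any lift is an isomorphism, so
\[
\omega=I\cdot\Big(1+\sum_mc_m\chi^m\Big)\Omega\qquad\text{with }c_m\in J.
\]
Multiplying by a unit of $A$, we may assume that $c_0=0$. Choose $n_m\in N_\QQ$ with $\pr{n_m}m=1$ for $m\ne0$. We change the trivialization by using $\chi^p(1+\sum_mc_m\pr{n_m}p\chi^m)$ as the new monomials. This changes nothing modulo $J$, and by \eqref{eq lin} we now have
\begin{equation}\label{eq omega}
\omega=I\,\Omega .
\end{equation}

\emph{Step 2: a first lift.} Choose a unimodular fan on whose cones $\bar\varphi$ is linear. Let $p$ be the primitive generator of one of its rays, and put $\tau=\sigma\cap p^\perp$. For every $v\in\tau$ there is a boundary chamber $(C,v)$ with $p\in C$. So $\chi^pe^{\bar\varphi(p)}$ is a unit of $\bar B_v$, by Proposition~\ref{prop family}(2). By Lemma~\ref{lem hartogs} it is a unit of $\bar B_\tau$. We lift it to a unit $\chi^pe^{\varphi^0(p)}$ of $B_\tau$, and we extend $\varphi^0$ linearly on each cone of the fan. Then $\varphi^0$ lifts $\bar\varphi$, and
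\begin{equation}\label{eq unit}
\chi^pe^{\varphi^0(p)}\text{ is a unit of }B_v\text{ for all }v\text{ and all }p\in F_v\cap M .
\end{equation}

\emph{Step 3: solving the equation.} Let $\varphi=\varphi^0+\sum\eta_m\chi^m$ be the solution from Lemma~\ref{lem lift}(1). For $p\in F_v$ we have $\eta_m(p)=0$ unless $m\in S_v$. Since $J[S_v]\subseteq B_v$, property \eqref{eq unit} also holds for $\varphi$.

\emph{Step 4: recovering the deformation.} Let $(C,v)$ be a boundary chamber. Put $B':=g_C^{-1}B_v$ and $I':=g_C^{-1}I_v$. By Step 3, the ring $B'$ contains $A[v^\perp]$. Let $x=\chi^e$ with $\pr ve=1$, and let $x'\in I'$ lift $x$. By Nakayama's lemma and flatness,
\[
B'=A[v^\perp][x'],\qquad A[M]=A[v^\perp][x'^{\pm1}].
\]
Write $x=x'\exp\big(\sum_{j\in\ZZ}y_jx'^j\big)$ with $y_j\in\mm[v^\perp]$. If $\Omega_v$ is the volume form of the torus $\Spec A[v^\perp]$, then
\[
x'\Omega=\pm\Big(1+\sum_jj\,y_jx'^j\Big)\,dx'\wedge\Omega_v .
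\]
This form is regular on $\Spec B'$, by \eqref{eq omega} and because $g_C$ preserves $\Omega$. So $y_j=0$ for $j<0$. Hence $x\in B'$, and $B'=A[S_v]$.

We have shown that $B_v=g_CA[S_v]$ for all boundary chambers. By Lemma~\ref{lem hartogs}, $B=B_\varphi$. So $\varphi$ is regular, and $I\,\Omega=\omega=I_\varphi\,\Omega$ gives $I=I_\varphi$. Finally we apply $g_{C_0}^{-1}$, which is the identity modulo $J$. By Lemma~\ref{lem lift}(2) this makes the solution normalized.
\end{proof}

\begin{proposition}\label{prop rigid}
Let $A\to\bar A$ be a small extension, and let $\varphi,\varphi'\in\cM(A)$ agree modulo $J$. Let $\alpha:(B_\varphi,I_\varphi)\to(B_{\varphi'},I_{\varphi'})$ be an isomorphism that is the identity modulo $J$. Then $\varphi=\varphi'$, and
\[
\alpha(\chi^p)=\chi^p\Big(1+\sum_{m\in S}\pr{n_m}p\chi^m\Big)\qquad\text{for some }n_m\in N\otimes J.
\]
\end{proposition}
\begin{proof}
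On the torus, $\alpha$ has the stated form with a sum over all $m\in M$. Write $\varphi'-\varphi=\sum\eta_m\chi^m$. Then $\partial_m\eta_m=0$ by \eqref{eq lin}. For a boundary chamber $(C,v)$, the automorphism
\[
(g'_C)^{-1}\alpha g_C:\ \chi^p\mapsto\chi^p\Big(1+\sum_m\big(\pr{n_m}p-\eta_{m,C}(p)\big)\chi^m\Big)
\]
preserves $A[S_v]$ and $A[S_v^\circ]$, by Proposition~\ref{prop family}(2). Applying it to the $p$ with $\pr vp\in\{0,1\}$, we find that $\eta_{m,C}=n_m$ whenever $\pr vm<0$. So for $m\notin S$, the function $\eta_m|_{E_m}$ is the restriction of the linear form $n_m$, which vanishes at $m$. Theorem~\ref{th free} gives $\varphi=\varphi'$. Then $n_m=0$ for all $m\notin S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th intro}]
It remains to prove (3). The map $\cM\to\Def_{(X,\partial X)}$ is smooth by Proposition~\ref{prop smooth}. In particular it is surjective on tangent spaces. It is injective on tangent spaces by Proposition~\ref{prop rigid}, applied to $k[\epsilon]\to k$.
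\end{proof}

\subsection{Prescribed degrees}
Let $M'\subseteq M$ be a subgroup. A deformation \emph{in the degrees $M'$} is a deformation $(B,I)$ that is graded by $M/M'$, compatibly with the grading of $k[S]$ and with $A$ in degree zero. Let $\cM_{M'}\subseteq\cM$ be the closed subscheme given by $\varphi_m=0$ for all $m\notin M'$.

\begin{corollary}\label{cor graded}
The family over $\cM_{M'}$ is miniversal for the deformations of $(X,\partial X)$ in the degrees $M'$.
\end{corollary}
\begin{proof}
Over $\cM_{M'}$ all the $g_C$ are homogeneous, so the family is graded. In the proof of Proposition~\ref{prop smooth} we can choose the trivialization, the map $I\to\omega$ and the units of Step 2 to be homogeneous. Then only exponents in $M'$ occur, also in Lemma~\ref{lem lift}. Proposition~\ref{prop rigid} applies without change.
\end{proof}

Now let $Y$ be a projective toric variety with an ample line bundle $H$. Let $X$ be the cone $\Spec\bigoplus_{j\ge0}H^0(Y,H^j)$, and let $M'\subset M$ be the sublattice $[j=0]$. The group $T(A):=\Hom(M,1+\mm)$ acts on $A[M]$ by $\chi^p\mapsto t(p)\chi^p$. It acts on $\cM_{M'}(A)$ by $\varphi\mapsto t\circ\varphi$.

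\begin{corollary}\label{cor proj}
The isomorphism classes of deformations of $(Y,\partial Y,H)$ over $A$ are the orbits of $T(A)$ on $\cM_{M'}(A)$. The section ring of every such deformation has a basis $(\vartheta_p)_{p\in S}$ of theta functions. This basis is unique up to the rescalings $\vartheta_p\mapsto t(p)\vartheta_p$ with $t\in T(A)$.
\end{corollary}
\begin{proof}
The higher cohomology of $H^j$ vanishes for $j\geq0$, and that of $H^j(-\partial Y)$ vanishes for $j>0$ \cite[Section 9.2]{CLS}. So passing to section rings identifies the deformations of $(Y,\partial Y,H)$ with those of $(X,\partial X)$ in the degrees $M'$.

We claim that every graded isomorphism $(B_\varphi,I_\varphi)\to(B_{\varphi'},I_{\varphi'})$ of deformations is given by some $t\in T(A)$ with $\varphi'=t\circ\varphi$. By induction over small extensions, and after applying an element of $T(A)$, we are in the situation of Proposition~\ref{prop rigid}. The claim follows because $S\cap M'=\{0\}$. Finally, by \eqref{eq lambda}, $t$ maps the function $\vartheta_p$ of $\varphi$ to $t(p)$ times the function $\vartheta_p$ of $t\circ\varphi$.
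\end{proof}

\section{The Gorenstein case}\label{sec gor}

\subsection{Convex solutions}
We first evaluate condition (b) of Proposition~\ref{prop local} for a single wall. This lemma does not need $X$ to be Gorenstein.

\begin{lemma}\label{lem edge}
Let $\tau=\cone(v,w)$ be a two-dimensional face, and let $R\in M$ satisfy $\pr vR=\pr wR=1$. Write $v-w=\ell n$, with $n$ primitive and $\ell>0$. Let $h(\chi^p)=\chi^pf^{\pr np}$ with $f\in1+\mm[n^\perp]$. Then $A[S_v]\cap hA[S_w]$ surjects onto $k[S_\tau]$ if and only if $\chi^{\ell R}f\in A[S_\tau]$.
\end{lemma}
\begin{proof}
Put $u=\chi^R$ and $Q=A[\tau^\perp][u]=A[S_\tau\cap n^\perp]$. Choose $x=\chi^e$ with $\pr ne=1$ and $\pr we=0$, and put $y=u^\ell/x$. The ring $A[S_\tau]$ is generated over $Q$ by $x$ and $y$. Moreover,
\[
A[S_v]=Q[y^{\pm1}],\qquad hA[S_w]=Q[(xf)^{\pm1}],\qquad (xf)\,y=u^\ell f.
\]
If $u^\ell f\in Q$, then $Q$, $xf$ and $y$ lie in both rings, and the intersection surjects. Conversely, both rings are graded by $n$. If $x$ lifts to the intersection, then the degree one part of a lift can be written as $ay^{-1}=b\,xf$, with $a,b\in Q$ and $b\equiv1$ modulo $\mm$. Hence $u^\ell f=a/b\in Q$.
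\end{proof}

For the rest of this subsection let $X$ be Gorenstein. So there is an $R\in M$ with $\pr vR=1$ for all $v$, and the $v$ are the vertices of $P$. We put $u=\chi^R$. The projection $\sv\to M_\RR/\RR R$ maps the facets $F_v$ onto the maximal cones of the normal fan of $P$.

If $\partial_R\varphi=0$, we take as chambers the preimages of the maximal cones of a refinement of the normal fan. Then every chamber is a boundary chamber. A general point of a wall $\dd$ attains its minimum on $P$ at a vertex or along an edge. We denote the lattice length of this face by $\ell_\dd\geq0$, and the cone over it by $\tau_\dd$.

\begin{definition}
A solution is \emph{convex} if $\partial_R\varphi=0$ and $u^{\ell_\dd}f_\dd\in A[S_{\tau_\dd}]$ for every wall $\dd$.
\end{definition}

\begin{theorem}\label{th gor}
A normalized solution is regular if and only if it is convex.
\end{theorem}
\begin{proof}
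Assume first that $\partial_R\varphi=0$. The boundary chambers at a vertex $v$ are connected through walls with $\tau_\dd=\RR_{\geq0}v$. The normal $n$ of such a wall takes the value $1$ on $v^\perp\cap M$, because $\pr nR=0$ and $M=(v^\perp\cap M)\oplus\ZZ R$. So the automorphism \eqref{eq wall} preserves $A[S_v]$ if and only if $f_\dd\in A[S_v]$. Thus condition (a) of Proposition~\ref{prop local} is convexity at the walls dual to vertices. Given (a), condition (b) is convexity at the walls dual to edges, by Lemma~\ref{lem edge}.

It remains to show that every $\varphi\in\cM(A)$ satisfies $\partial_R\varphi=0$. By induction over small extensions, $\partial_R\varphi=\sum_mr_m\chi^m$, where each $r_m$ is a $J$-valued function on the chambers. By (N1), it is enough to show that each $r_m$ is constant.

By \eqref{eq wall}, the jump of $\partial_R\varphi$ across a wall is $\pr nR\,g_C(\log f_\dd)$. If it is not zero, then $\log f_\dd\in J[n^\perp]$, and the jump equals $\pr nR\log f_\dd$. So $r_m$ jumps only across walls parallel to $m$. It is therefore constant along general lines in the direction $m$.

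Let $m\in S$. Evaluating \eqref{eq N2} at $R$ shows that $r_m$ takes the same value on all the chambers containing $m$. For $m=0$ these are all the chambers. For $m\ne0$, every half line in $\sv$ with direction $m$ ends in one of them. So $r_m$ is constant.

Let $m\notin S$. Since $\partial_R\bar\varphi=0$, we have $u\in I_{\bar\varphi}$. It lifts to an element $u(1+\sum_{m'}c_{m'}\chi^{m'})$ of $I_\varphi$, with $c_{m'}\in J$. The automorphism $g_C^{-1}$ maps this element to $u\big(1+\sum_{m'}(c_{m'}-r_{m'}(C))\chi^{m'}\big)$. So $r_m(C)=c_m$ for all boundary chambers $(C,v)$ with $\pr vm<0$. Every general half line with direction $m$ leaves $\sv$ through such a chamber. Again $r_m$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th intro gor}]
The first statement is Theorem~\ref{th gor}. The ideals $I$ that make a flat deformation $B$ of $k[S]$ into a deformation of the pair are exactly those generated by a lift of $u$. Such generators lift along small extensions. So the map $\Def_{(X,\partial X)}\to\Def_X$ is smooth, and the family is versal for $X$.
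\end{proof}

\begin{example}
Take $M'=\ZZ R$. Then every $\varphi$ with $\partial_R\varphi=0$ solves \eqref{eq MA}, and (N2) says that $f_\dd\in1+u^{-1}\mm[u^{-1}]$. Convexity says that $\varphi$ bends only along the normal fan of $P$, and that $F_e:=u^{\ell_e}f_e$ is a monic polynomial in $u$ for every edge $e$. A function with these bends exists if and only if
\[
\prod_{e\subset\varepsilon}F_e(u)^{\pr{n_e}p}=1
\]
for all two-dimensional faces $\varepsilon$ of $P$ and all $p\in M$. Here the $n_e$ are the primitive edge vectors, oriented around $\varepsilon$. These are the equations of \cite{Alt97,Fil20}.
\end{example}

\begin{example}
Let $X=\mathbb A^3$, and deform its boundary to the zero set of
\[
u=x_1x_2x_3-a_1x_1-a_2x_2-a_3x_3.
\]
The solution has six walls. For $\{i,j,l\}=\{1,2,3\}$, it lifts the monomials $x_i$, $x_jx_l$ and $x_1x_2x_3$ to $x_i$, $x_jx_l-a_i$ and $u$. The identities
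\[
x_j\cdot x_l=(x_jx_l-a_i)+a_i,\qquad (x_ix_j-a_l)(x_ix_l-a_j)=x_iu+a_ix_i^2+a_ja_l
\]
give the wall functions. In the monomials of an adjacent chamber, they are $1+a_ix_i/u$ at the vertices of $P$, and $1+a_ix_i/u+a_ja_l/(x_iu)$ at its edges. The last term is created by the interaction of two different degrees.
\end{example}

\subsection{\texorpdfstring{$\QQ$}{Q}-Gorenstein deformations}
Let $X$ be $\QQ$-Gorenstein, so that $R$ exists in $M_\QQ$. Its index one cover $\widetilde X$ is the Gorenstein toric variety with the same cone and the character lattice $\widetilde M=M+\ZZ R$. A $\QQ$-Gorenstein deformation of $X$ is the degree zero part of an $\widetilde M/M$-graded deformation of $\widetilde X$. A deformation of a projective variety is $\QQ$-Gorenstein if it is so locally.

\begin{corollary}\label{cor qg}
\begin{enumerate}
\item The convex normalized solutions for $\widetilde X$ with exponents in $M$ give a versal $\QQ$-Gorenstein deformation of $X$.
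\item Let $Y$ be a toric Fano variety, given by the spanning fan of a polytope $P$, and let $\sigma$ be the cone over $P\times\{1\}$. Every $\QQ$-Gorenstein deformation of $Y$ over $A$ is $\operatorname{Proj}B_\varphi$, for a convex normalized solution $\varphi$ whose exponents vanish on $(0,1)$.
\end{enumerate}
\end{corollary}
\begin{proof}
A homogeneous lift of $u$ extends along small extensions. So (1) follows from Corollary~\ref{cor graded} and Theorem~\ref{th gor}. In (2) we have $k[S]=\bigoplus_{j\geq0}H^0(Y,-jK_Y)$. In a $\QQ$-Gorenstein deformation, the reflexive powers of the dualizing sheaf are flat and commute with base change. Moreover $H^1(Y,-jK_Y)=0$ for $j\geq0$ \cite[Section 9.2]{CLS}. So the anticanonical ring is a graded deformation of $k[S]$, and we conclude as in (1).
\end{proof}

\section{A singular component}\label{sec node}

Along one ray of degrees, the components of the versal base come from Minkowski decompositions, with one parameter for each summand \cite{Alt97,Fil26}. We show that this picture fails for two degrees.

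Let $\sigma\subset\RR^3$ be generated by
\[
v_1=(1,0,0),\quad v_2=(1,1,1),\quad v_3=(0,1,0),\quad v_4=(1,1,-1).
\]
Then $\sv$ is generated by $(1,0,\pm1)$ and $(0,1,\pm1)$. So $X$ is the cone over $\PP^1\times\PP^1$, embedded by $\mathcal O(1,2)$. The two-dimensional faces of $\sigma$ are smooth. We put $M'=\ZZ^2\times\{0\}$, $x=\chi^{(1,0,0)}$ and $y=\chi^{(0,1,0)}$.

\begin{lemma}\label{lem pert}
Let $A\to\bar A$ be a small extension. Let $\varphi$ be a solution, and let $\varphi'=\varphi+\sum\eta_m\chi^m$ be a regular solution with $\eta_m\in\PL(J)$. Let $(C,v)$ and $(C',w)$ be boundary chambers such that $\tau=\cone(v,w)$ is a face and $g_CA[S_v]\cap g_{C'}A[S_w]$ surjects onto $k[S_\tau]$. If $m$ is negative on $v$ and $w$, then $\eta_{m,C}=\eta_{m,C'}$, unless $v\neq w$ and $\pr vm=\pr wm=-1$. In the exceptional case the difference vanishes on $\tau^\perp+\QQ m$.
\end{lemma}
\begin{proof}
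Let $p\in S_\tau$, and let $f$ be a lift of $\chi^p$ to the given intersection. Since $\varphi'$ is regular, some element $f+\sum c_m\chi^{p+m}$ with $c_m\in J$ lies in $(B_{\varphi'})_\tau$. If $p+m$ is negative on $v$ and $w$, this forces $\eta_{m,C}(p)=c_m=\eta_{m,C'}(p)$. This applies to all $p\in\tau^\perp$. If $v\neq w$ and, say, $\pr wm\leq-2$, it also applies to a $p$ with $\pr vp=0$ and $\pr wp=1$. Finally, both linear forms vanish at $m$, by \eqref{eq lin}.
\end{proof}

\begin{proposition}\label{prop node}
The miniversal base of $(X,\partial X)$ in the degrees $M'$ is
\[
\cM_{M'}=\operatorname{Spf}k[[a,b,a',b']]/(ab-a'b').
\]
\end{proposition}
\begin{proof}
The picture shows a cross-cut of $\sv$ with five segments and their wall functions.
\[
\begin{tikzpicture}[xscale=1.5,yscale=0.9]
\draw[thick] (-2,-2) rectangle (2,2);
\draw (-2,-2)--(2,0)--(-2,2);
\draw (2,-2)--(-2,0)--(2,2);
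\draw[very thick] (0,-1)--(0,1);
\node at (-2.3,1) {$F_{v_1}$};
\node at (2.3,1) {$F_{v_3}$};
\node at (0,-2.35) {$F_{v_2}$};
\node at (0,2.35) {$F_{v_4}$};
\node at (2.15,0) {$x$};
\node at (-2.15,0) {$y$};
\node at (-0.75,-1.72) {\scriptsize $1+a/x$};
\node at (0.75,-1.72) {\scriptsize $1+b/y$};
\node at (-0.75,1.72) {\scriptsize $1+a'/x$};
\node at (0.75,1.72) {\scriptsize $1+b'/y$};
\node at (0.55,0) {\scriptsize $1+ab/xy$};
\end{tikzpicture}
\]
The two lower segments have the normals $(0,1,1)$ and $(1,0,1)$. Their automorphisms \eqref{eq wall} fix $\chi^{(1,1,-1)}$ and are given by
\[
h_1:(x,y)\mapsto\big(x,\,y(1+a/x)\big),\qquad h_2:(x,y)\mapsto\big(x(1+b/y),\,y\big).
\]
Both $h_2h_1$ and $h_1h_2$ map $xy$ to $z=xy+bx+ay$, and
\[
h_2h_1(x)\cdot h_1h_2(y)=(x+a)(y+b)=z+ab.
\]
So the two compositions differ by a wall with the function $1+ab/xy$, which is the vertical segment. The upper crossing requires the function $1+a'b'/xy$ on the same segment. Hence the picture defines a solution when $ab=a'b'$. It satisfies (N2), and we normalize it by $g_{C_0}=\operatorname{id}$.

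This solution is regular by Proposition~\ref{prop local}. Condition (a) holds since $1/x\in k[S_{v_3}]$ and $1/y\in k[S_{v_1}]$. Condition (b) holds at the four corners by Lemma~\ref{lem edge}. So we obtain a map from the quadric to $\cM_{M'}$, and it is injective on tangent spaces.

Apply Lemma~\ref{lem pert} to $k[\epsilon]\to k$ and $\varphi=0$. By Theorem~\ref{th free}, a tangent vector of $\cM_{M'}$ is determined by the differences in the exceptional cases. Each corner is exceptional for exactly one $m\in M'$, and the difference then lies in a line. So the tangent space has dimension four. By \cite{Sch}, $\cM_{M'}=\operatorname{Spf}k[[a,b,a',b']]/\mathfrak a$ with $\mathfrak a\subseteq(ab-a'b')$.

Suppose that the inclusion is strict. Then all elements of $\mathfrak a$ have order at least three. Let $A=k[a,b]/(a^2,b^2)$ and $J=(ab)$. It follows that our solution over $A/J$, with $a'=b'=0$, lifts to some $\varphi'\in\cM(A)$. Another lift is the solution $\varphi$ in which the vertical wall is prolonged up to $F_{v_4}$. Write $\varphi'-\varphi=\sum\eta_m\chi^m$, and consider $m=(-1,-1,0)$. It is negative on all the $v_i$ and exceptional for no corner.

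Let $C$ and $C'$ be the boundary chambers at the two ends of $F_{v_4}$. Lemma~\ref{lem pert} applies at the four corners and along the other three facets, and it gives $\eta_{m,C}=\eta_{m,C'}$. Therefore $(g'_C)^{-1}g'_{C'}$ is the identity modulo $J$, and it has the same non-zero term in degree $m$ as $g_C^{-1}g_{C'}$. This term does not preserve $A[S_{v_4}]$, which contradicts condition (a) for $\varphi'$.
\end{proof}

This base is normal and not $\QQ$-factorial. So it is not even the image of a smooth germ under a finite map.

\end{document}
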